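\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Dt}{\mathcal D_t}
\newcommand{\tX}{\tilde X}
\newcommand{\p}{\partial}
\newcommand{\bz}{{\bar z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Direct construction method for nonlocal conservation laws:\\
Classification for gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The multiplier method is extended to nonlocal conserved densities, and its determining equations are solved at all orders for periodic gravity water waves. A density may be any smooth expression formed with derivatives, Hilbert or Riesz transforms and the Dirichlet--Neumann operator, nested any number of times, and it may depend explicitly on time and position. In every dimension, at every depth and on any open set of states, each conserved integral of this kind is functionally dependent on energy, horizontal momentum, mass and, in deep water, vertical momentum. All symmetries of the same kind are classical too. Thus water waves have no hierarchy like that of the Benjamin--Ono equation.
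\end{abstract}

\section{Introduction}

In this paper we classify the conservation laws of gravity water waves whose densities contain nested nonlocal operators. The starting point is the direct method of Anco and Bluman \cite{AB}, which computes the local conservation laws of an evolution system, up to a prescribed order, from a linear system for multipliers.

For a nonlocal equation, local densities are too narrow a class. The higher integrals of the Benjamin--Ono equation, for instance, contain nested Hilbert transforms \cite{BK}. Whether water waves have such a hierarchy is one form of the question of their integrability, which was raised by Dyachenko and Zakharov \cite{DZ} and is described as open in \cite{DDLZ}. We prove that they do not, without any assumption of small amplitude or analyticity.

In Sec.~\ref{general} we state the theorems and derive a determining system for the symbol of a linearized multiplier. We solve it in Sec.~\ref{high} for fluids of dimension three or more, and in Sec.~\ref{plane} for plane waves. In Sec.~\ref{summary} we summarize the method and compare the results with earlier work.

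The fluid occupies $-h<y<\eta(t,x)$, where $x\in\mathbb T^d$, $d\ge1$ and $0<h\le\infty$. Gravity is $g>0$, and there is no surface tension. For $f\in C^\infty(\mathbb T^d)$, let $\phi$ be the harmonic function equal to $f$ on the surface, with $\phi_y=0$ at the bottom (or with gradient tending to zero if $h=\infty$). The Dirichlet--Neumann operator and the surface values of $\phi_y$ and $\nabla\phi$ are
\[
Gf=(\phi_y-\nabla\eta\cdot\nabla\phi)|_{y=\eta},\qquad
B_f=\frac{Gf+\nabla\eta\cdot\nabla f}{1+|\nabla\eta|^2},\qquad V_f=\nabla f-B_f\nabla\eta .
\]
Let $\psi$ be the velocity potential at the surface, and put $B=B_\psi$, $V=V_\psi$. The state $u=(\eta,\psi)$ evolves by the system $u_t=\cE(u)$ given by \cite{Z,CS}
\begin{equation}\label{ww}
\eta_t=G\psi,\qquad \psi_t=-g\eta-\tfrac12|V|^2+\tfrac12B^2-BV\cdot\nabla\eta .
\end{equation}
This is a canonical Hamiltonian system. Its classical integrals are
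\begin{equation}\label{classical}
\mathcal H=\tfrac12\int(\psi G\psi+g\eta^2),\quad
\mathcal P_j=\int\psi\,\p_j\eta,\quad \mathcal M=\int\eta,\quad
\mathcal K=\int(\psi+gt\eta),
\end{equation}
where $\mathcal H$ is the Hamiltonian and $\mathcal K$ is included only if $h=\infty$.

Call a real Fourier multiplier \emph{admissible} if it is a classical pseudodifferential operator whose homogeneous terms are polynomials in $\xi$ and $|\xi|^{\pm1}$. When $d=1$ we also require that no term has negative degree. Put $\Gamma=|\nabla|^{-1}G$ and $\Gamma^*=G|\nabla|^{-1}$, where $|\nabla|^{-1}$ annihilates constants. Fix a nonempty set $\cU$ of pairs $(t,u)$ that is open in the $C^\infty$ topology.

\begin{definition}\label{field}
The \emph{quasi-local fields}, or simply \emph{fields}, form the smallest class of maps $\cU\to C^\infty(\mathbb T^d)$ that contains $t$, $\eta$, $\psi$ and the smooth functions of $x$, and is closed under
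\begin{itemize}
\item[(i)] $(f_1,\dots,f_k)\mapsto\Phi(f_1,\dots,f_k)$, for $\Phi$ smooth on an open set containing the values of its arguments;
\item[(ii)] admissible Fourier multipliers, $\Gamma$ and $\Gamma^*$.
\end{itemize}
\end{definition}

For example, derivatives, Hilbert and Riesz transforms, $\tanh(h|\nabla|)$ and the mean over $\mathbb T^d$ are admissible. The class is closed under $G=|\nabla|\Gamma$, so it contains $B$, $V$ and the components of $\cE$. For $d=1$ it is closed under $\p_x^{-1}G$, the Hilbert transform in the conformal parameter of the surface, so it also contains the densities that are written in conformal variables.

Repeated indices are summed, and $\{f_1,f_2\}=\p_\xi f_1\cdot\p_xf_2-\p_xf_1\cdot\p_\xi f_2$.

\section{General treatment}\label{general}

Let $\gamma=I+\nabla\eta\otimes\nabla\eta$ be the metric of the surface, $J=\sqrt{\det\gamma}$, and
\[
s=\gamma^{jk}\xi_j\xi_k,\qquad s_0=|\xi|^2 .
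\]
We use two known facts about $G$.

\smallskip\noindent
(G1) $G$ is symmetric and depends smoothly on $\eta$. The derivative of $Gf$ in the direction $\theta$, for fixed $f$, is $-G(\theta B_f)-\nabla\cdot(\theta V_f)$ \cite{Lannes}.

\smallskip\noindent
(G2) $G$ is a classical pseudodifferential operator, and a smooth family of surfaces gives a smooth family of such operators. Its principal symbol is $Js^{1/2}$. Each homogeneous term of its symbol is a polynomial in $\xi$ and $s^{\pm1/2}$, with coefficients that are smooth functions of finitely many derivatives of $\eta$. This is the outcome of the usual factorization of the Laplacian, in which each step divides by the principal symbol \cite{LU}. For $d=1$, $G-|\nabla|$ is smoothing \cite{BM,BBHM}.
\smallskip

Let $\cO$ be the algebra of operators generated by multiplication by fields and by the operators in Definition~\ref{field}(ii). It is closed under transposition and maps fields to fields. By (G1) and induction on the construction of a field $f$, its derivative with respect to $u$ has the form
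\begin{equation}\label{deriv}
f'[w]=O_1w^\eta+O_2w^\psi,\qquad O_1,O_2\in\cO .
\end{equation}
So a pair of fields $X=(X^\eta,X^\psi)$ acts on fields as the derivation $Xf=f'[X]$, and likewise on $\cO$.

The time derivative on the solution space is $\Dt=\p_t+\cE$. The material derivative is
\[
D=\Dt+L_V ,
\]
where $L$ denotes the Lie derivative on $\mathbb T^d$. By (G1), the linearization of \eqref{ww} in the variables $\theta=\delta\eta$ and $q=\delta\psi-B\theta$ is \cite{Lannes}
\begin{equation}\label{lin}
D\theta=Gq,\qquad Dq=-a\theta,\qquad a=g+DB .
\end{equation}
Here $q$ is a scalar, while $\theta$ and $a^{-1}$ are densities.

The coefficient $a$ is the surface value of minus the vertical pressure gradient, and $a>0$. Indeed, the pressure is superharmonic, vanishes on the surface and increases downwards at the bottom, so Hopf's lemma applies. Let $\nu$ be the upward unit normal. In a freely falling frame, Euler's equation on the surface reads
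\begin{equation}\label{euler}
Z=(x,\eta+\tfrac12gt^2),\qquad v=DZ,\qquad D^2Z=\alpha\nu,\qquad\alpha=aJ ,
\end{equation}
where $\alpha$ and the components of $Z$ are scalars.

\begin{definition}
A \emph{quasi-local symmetry} is a pair of fields $X$ that commutes with $\Dt$. Equivalently, $\theta=X^\eta$ and $q=X^\psi-BX^\eta$ satisfy \eqref{lin}. A \emph{quasi-local conservation law} is an integral $I=\int f\,dx$ of a field such that $\Dt I=0$ on $\cU$. Its \emph{multipliers} are $\Lambda_\eta=\delta I/\delta\eta$ and $\Lambda_\psi=\delta I/\delta\psi$.
\end{definition}

By \eqref{deriv}, the multipliers are the fields $O_1^*1$ and $O_2^*1$. Differentiating $\Dt I=0$ with respect to $u$ shows that they solve the adjoint of the linearized system. Since \eqref{ww} is canonical, $X=(\Lambda_\psi,-\Lambda_\eta)$ is then a quasi-local symmetry.

\begin{theorem}\label{thmsym}
For all $d\ge1$, $0<h\le\infty$ and $\cU$, every quasi-local symmetry of \eqref{ww} is
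\begin{equation}\label{symlist}
X=c_0\,\cE+\sum_{j=1}^d c_j\,\p_ju+c'\,(0,1)+c''\,(1,-gt),
\end{equation}
where the coefficients are independent of $x$ and annihilated by $\Dt$, and $c''=0$ if $h<\infty$.
\end{theorem}

\begin{theorem}\label{thmcons}
Let $I$ be a quasi-local conservation law of \eqref{ww}. At every point of $\cU$, its differential is a linear combination of the differentials of the integrals \eqref{classical}. Near any point where those differentials are independent, $I$ is a function of the integrals \eqref{classical}.
\end{theorem}

No bound is placed on the number of derivatives or of nested operators, and $\cU$ may be an arbitrarily small neighbourhood of an arbitrarily large wave.

\subsection{Symbols of linearizations}

A \emph{local field} is a complex function on an open subset of $\cU\times\mathbb R^d$ that is a smooth function of $x$ and of finitely many fields. It is \emph{constant} if it is annihilated by $\nabla$ and $D$. We shall prove identities on a dense open set, so we shrink open sets freely.

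Let $\cS$ be the ring of polynomials in $\xi$, $s^{\pm1/2}$ and $s_0^{\pm1/2}$ with local fields as coefficients. Let $\Psi$ be the algebra of formal pseudodifferential operators whose homogeneous terms lie in $\cS$ and have integer degree. For $d=1$ we consider only $\xi>0$. By (G2), each $O\in\cO$ has a symbol in $\Psi$, and the symbol of $XO$ is $X$ applied to the symbol of $O$.

Let $M$ be the free left $\Psi$-module with generators $\delta\eta$ and $\delta\psi$. Taking symbols in \eqref{deriv} defines $\delta f\in M$, and the chain rule extends $\delta$ to local fields. If $f$ vanishes on an open set, then so does $\delta f$. This is because $f'[w]$ vanishes on a fixed neighbourhood in $x$ for all $w$, which forces the symbol to vanish there. Hence $\delta$ is well defined, and identities between local fields may be linearized. If $\nabla f=0$, then $\p_j\delta f=0$ for all $j$, and so $\delta f=0$.

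A pair of fields $X$ acts on $M$ by the Leibniz rule, with $X\delta\eta=\delta X^\eta$ and $X\delta\psi=\delta X^\psi$. Symmetry of second derivatives gives $\delta(Xf)=X\delta f$. The same construction defines $\Dt$ and $D$ on $M$. A symmetry commutes with $\Dt$ on $M$, and \eqref{lin} holds in $M$. Thus $q$ and $Dq$ form a basis of $M$, and
\begin{equation}\label{second}
D^2q+\beta Dq+Nq=0,\qquad \beta=aD(a^{-1}),\qquad N=aG .
\end{equation}
The principal symbol of $N$ is $\lambda^2$, where $\lambda=\alpha^{1/2}s^{1/4}$ is the frequency of short waves.

For $P\in\Psi$ put $\dot P=\Dt P+[V\cdot\nabla,P]$. If $P$ has principal symbol $p$, then the symbol of $\dot P$ of the same degree is $Dp=\Dt p+\{V\cdot\xi,p\}$.

Give $q$ order $0$ and symbol $1$, and give $Dq$ order $\frac12$ and symbol $i\lambda$. Each nonzero element of $M$ then has an order in $\frac12\mathbb Z$ and a principal symbol. By \eqref{second}, \emph{$D$ raises the order by exactly $\frac12$ and multiplies the principal symbol by $i\lambda$}. So $D$ is injective on $M$, and successive approximation shows that it is surjective. The same holds for tensors with components in $M$.

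\subsection{Symbol determining system}

Let $X$ be a quasi-local symmetry, and write $Xq=Pq+QDq$ and $U=XV$. Then $[X,D]=L_U$. Apply $X$ to \eqref{second}, and use \eqref{second} to eliminate $D^2q$ and $D^3q$. The coefficients of $Dq$ and $q$ give
\begin{align}
2\dot P+[\beta,P]+\ddot Q+\beta\dot Q-Q\dot\beta+[N,Q]-(2\dot Q+[\beta,Q])\beta&=-2U\cdot\nabla-X\beta,\label{E1}\\
\ddot P+\beta\dot P+[N,P]-(2\dot Q+[\beta,Q])N-Q\dot N&=-(DU+\beta U)\cdot\nabla-XN.\label{E2}
\end{align}
For $d=1$, the symbols of $\Gamma$ and $\Gamma^*$ equal $1$, so $P$ and $Q$ are differential operators. The following lemma is proved in Secs.~\ref{high} and~\ref{plane}.

\begin{lemma}\label{key}
Let $p,b\in\cS$ be homogeneous, and polynomial in $\xi$ if $d=1$.
\begin{itemize}
\item[(i)] If $D(\lambda b)=0$, then $b=0$.
\item[(ii)] If $\deg p\ge2$, $Dp=0$ and $D(\lambda b)=-i\{\lambda,p\}$, then $p=0$.
\item[(iii)] If $Dp$ is polynomial in $\xi$, then so is $p$.
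\item[(iv)] If $s\lambda^{-1}D(\lambda b)$ is polynomial in $\xi$, then so is $b$.
\end{itemize}
\end{lemma}

Let $P$ and $Q$ have orders $m$ and $k$, with principal symbols $p$ and $b$. If $k\ge\max(m,1)$, the terms of degree $k+1$ in \eqref{E2} give $D(\lambda b)=0$, contrary to (i). If $m\ge2$ and $k<m$, the terms of degree $m$ in \eqref{E1} give $Dp=0$. Those in \eqref{E2} then give $D(\lambda b_{m-1})=-i\{\lambda,p\}$, where $b_{m-1}$ is the term of degree $m-1$ of $Q$. This contradicts (ii). Therefore $m\le1$ and $k\le0$.

By \eqref{E1}, the term $p_1$ of degree one of $P$ satisfies $Dp_1=-iU\cdot\xi$. By (iii), $p_1=-iW\cdot\xi$ for a vector field $W$ with $DW=U$. This vector field is real. For $d\ge2$ the reason is that $P$ is the symbol of a real operator. For $d=1$ it follows from $D\Im W=0$ and Lemma~\ref{frozen} below.

The derivation
\[
X_L=X+L_W
\]
commutes with $D$. From now on we write $X_Lq=Pq+QDq$. These new operators have order at most zero, and they satisfy \eqref{E1} and \eqref{E2} with $X_L$ in place of $X$ and $U=0$. Let $c$ and $T$ be their terms of degree zero. The terms of degree one in \eqref{E2} give
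\begin{equation}\label{D1}
X_L\lambda=D(T\lambda).
\end{equation}
By (iv), $T$ is independent of $\xi$. By (i), applied to $\Im T$, it is real. The terms of degree zero in \eqref{E1} now give
\begin{equation}\label{D2}
2Dc+D^2T-\beta DT-TD\beta+X_L\beta=i\{\lambda^2,T\}.
\end{equation}

The main work is to show that $X_L$ moves the surface like a point transformation.

\begin{proposition}\label{point}
Locally on a dense open subset of $\cU\times\mathbb R^d$,
\[
X_LZ=Tv+\Omega Z+Y_0,\qquad \nabla T=0,\quad D^2T=0,\quad\nabla Y_0=0,\quad D^2Y_0=0,
\]
where $\Omega$ is a constant matrix that is the sum of a scalar matrix and a skew matrix.
\end{proposition}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thmsym}]
The symbol of $Xq$ is defined on all of $\cU\times\mathbb T^d$. So $W$ and $T$, which are values of its homogeneous terms at fixed $\xi$, are globally defined and periodic. The matrix $\Omega$ is determined algebraically by $\p_j(X_LZ-Tv)=\Omega\p_jZ$. By continuity, Proposition~\ref{point} holds everywhere.

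Both $X_LZ=(W,X^\eta+W\cdot\nabla\eta)$ and $v$ are periodic. Hence $\Omega$ annihilates horizontal vectors, which forces $\Omega=0$. Since $v=(V,B+gt)$, we obtain
\[
X_LZ=T(V,B)+(e,e_0),\qquad \nabla e=0,\quad\nabla e_0=0,\quad D^2e_0=2gDT .
\]
Thus $X^\eta=TG\psi-e\cdot\nabla\eta+e_0$, which has mean $e_0$. The first equation in \eqref{lin} shows that this mean is conserved. So $De_0=0$, and therefore $DT=0$.

The derivation $X_L-TD$ now commutes with $D$ and with the spatial differential. It maps $(x,\eta)$ to $(e,e_0)$, and hence maps $(V,B)=D(x,\eta)$ to $(De,0)$. Applying it to $d\psi=V\cdot dx+B\,d\eta$ gives
\[
d\bigl(X^\psi-T\Dt\psi+e\cdot\nabla\psi\bigr)=De\cdot dx .
\]
By periodicity $De=0$, and the expression in parentheses is a field $e_1$ independent of $x$. So $X-T\cE+e\cdot\nabla u=(e_0,e_1)$ is a symmetry. For this symmetry, \eqref{lin} reads
\[
e_0(\nabla\cdot V+GB)=0,\qquad De_1=-ge_0 .
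\]
The second equation gives \eqref{symlist}, with $c''=e_0$.

Finally let $h<\infty$. The harmonic function $\phi_y$ has surface value $B$ and Neumann data $-\nabla\cdot V$. If $\nabla\cdot V+GB=0$, it coincides with the harmonic extension of $B$. Then $\phi_y=\phi_{yy}=0$ at the bottom, so $\phi_y\equiv0$ and $\psi$ does not depend on $x$. Thus $e_0$ vanishes on a dense set, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcons}]
The symmetries $(\Lambda_\psi,-\Lambda_\eta)$ belonging to $\mathcal H$, $\mathcal P_j$, $-\mathcal M$ and $\mathcal K$ are the four types in \eqref{symlist}. This proves the first statement.

Suppose the differentials of \eqref{classical} are independent at a point. By the finite-dimensional implicit function theorem with parameters, the nearby common level sets are graphs over a convex neighbourhood in the common kernel of these differentials. For fixed $t$, $I$ is constant on each graph. So $I$ is a function of $t$ and of the integrals \eqref{classical}, and $\Dt I=0$ removes the dependence on $t$.
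\end{proof}

\section{Treatment of waves in three or more dimensions}\label{high}

In this section $d\ge2$. We identify polynomials in $\xi$ with symmetric tensors. When these are linearized, we write $\kappa$ for the frequency variable of $M$. The notation $\langle\kappa,\xi\rangle$ and $|\kappa|$ refers to the metric $\gamma$.

Let $\tau$ be the vector field with components in $M$ that solves $D\tau=\delta V$. The \emph{Lagrangian linearization}
\[
\delta_L=\delta+L_\tau
\]
commutes with $D$ and with the spatial differential, and it obeys the Leibniz rule for Poisson brackets. Since $D$ is injective, $Df=0$ implies $\delta_Lf=0$ for any tensor $f$.

Put $w=\delta_LZ$. Let $S$ be the velocity gradient at the surface. It is a symmetric trace-free matrix of fields, and $\p_jv=S\p_jZ$. The variation of the potential at a fixed point has surface value $q$, so
\begin{equation}\label{weq}
Dw=\delta_Lv=\mathsf Kq+Sw,\qquad \mathsf K=\gamma^{jk}(\p_kZ)\p_j+\nu J^{-1}G .
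\end{equation}
The principal symbol of $\mathsf K$ is the null vector $\mathsf k=i\kappa^\sharp+|\kappa|\nu$, where $\kappa^\sharp=\gamma^{jk}\kappa_j\p_kZ$. Hence $w$ has order $\frac12$ and symbol $\mathsf k/(i\lambda)$. From $\gamma_{jk}=\p_jZ\cdot\p_kZ$ and \eqref{euler},
\begin{equation}\label{ds}
\delta_Ls\ \text{has order $\tfrac32$ and symbol}\ \frac{2\langle\kappa,\xi\rangle^2}{i\lambda(\kappa)},\qquad
\delta_L\alpha=\nu\cdot D^2w\ \text{has order at most $\tfrac32$}.
\end{equation}

\subsection{Singularities on the null cones}

Symbols can be singular only on the complex cones $s=0$ and $s_0=0$. The flow does not preserve either cone, and this restricts the solutions of transport equations.

\begin{lemma}\label{generic}
On a dense open set, each of the pairs $(s,s_0)$, $(s,Ds)$, $(s_0,Ds_0)$ consists of coprime polynomials.
\end{lemma}

\begin{proof}
All these forms are real, and $s$ and $s_0$ are irreducible over $\mathbb R$. So it suffices to exclude proportionality on an open set. For the first pair this is the condition $\nabla\eta\neq0$.

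If $Ds=fs$, apply $\delta_L$ and take the symbol of order two. By \eqref{ds}, $\langle\kappa,\xi\rangle^2$ is then a multiple of $s$, which is false.

If $Ds_0=-2\xi_j\xi_k\p_jV^k$ is a multiple of $s_0$, apply $\delta$. Then $(\kappa\cdot\xi)(\mathsf k'\cdot\xi)$ is a multiple of $s_0$, where $\mathsf k'$ is the horizontal part of $\mathsf k$. A nonzero null vector is not vertical, so $\mathsf k'\ne0$. But $s_0$ has no real linear factor.
\end{proof}

Each element of $\cS$ or $\lambda\cS$ is locally a sum of terms $\Pi s^\mu s_0^{\mu_0}$ whose exponent pairs are distinct modulo $\mathbb Z^2$, where $\Pi$ is a polynomial divisible by neither $s$ nor $s_0$. This representation is unique, by monodromy around the two cones. We have
\begin{equation}\label{pole}
D(\Pi s^\mu s_0^{\mu_0})=\bigl(\mu\Pi s_0Ds+\mu_0\Pi sDs_0+ss_0D\Pi\bigr)s^{\mu-1}s_0^{\mu_0-1}.
\end{equation}
By Lemma~\ref{generic}, the factor in parentheses is not divisible by $s$ if $\mu\ne0$, and not divisible by $s_0$ if $\mu_0\ne0$. In other words, \emph{$D$ lowers each nonzero exponent by exactly one}.

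\begin{proof}[Proof of Lemma~\ref{key} for $d\ge2$]
In $\lambda b$ every exponent $\mu$ lies in $\frac14+\frac12\mathbb Z$ and so is nonzero. This gives (i). In (iv), the rule above forces $\mu\in\frac14+\mathbb Z_{\ge0}$ and $\mu_0\in\mathbb Z_{\ge0}$. In (iii), it forces $\mu,\mu_0\in\mathbb Z_{\ge0}$.

In (ii), $p$ and $b$ are polynomials, by (iii) and (iv). Put $H=\lambda^4=\alpha^2s$. The second hypothesis becomes
\[
4HDb+bDH+i\{H,p\}=0 .
\]
Apply $\delta_L$, and use $\delta_Lp=0$:
\[
4HD\delta_Lb+(\delta_Lb)DH+4(\delta_LH)Db+bD\delta_LH+i\{\delta_LH,p\}=0 .
\]
By \eqref{ds}, the third and fourth terms have order at most $2$, and the last has order at most $\frac52$. Hence $\delta_Lb$ has order at most $2$. The symbol of order $\frac52$ then shows that $s$ divides $(\kappa\cdot\p_\xi p)\langle\kappa,\xi\rangle^2$ for every real $\kappa\neq0$. So $s$ divides each $\p p/\p\xi_j$, and by Euler's identity it divides $p$. Since $Dp=0$, \eqref{pole} gives $p=0$.
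\end{proof}

\subsection{Solution of the determining system}

\begin{proof}[Proof of Proposition~\ref{point} for $d\ge2$]
\emph{Step 1: the deformation is conformal.} Equation \eqref{D2} has the form
\[
Dc=f+\tfrac i2\alpha\langle\xi,\nabla T\rangle s^{-1/2},
\]
with $f$ independent of $\xi$. If $\nabla T\ne0$, then by \eqref{pole} $c$ has a term with $\mu=\frac12$ and $\mu_0\in\mathbb Z_{\ge0}$. This is impossible, since $c$ has degree zero. So $\nabla T=0$, and $c$ is independent of $\xi$ by Lemma~\ref{key}(iii).

Write $T'=DT$, $T''=D^2T$ and $\tX=X_L-TD$. This derivation commutes with the spatial differential, and $[\tX,D]=T'D$. Equation \eqref{D1} says that $\tX\lambda=T'\lambda$. Hence there is a local field $\chi$ with
\begin{equation}\label{conf}
\tX\gamma=2\chi\gamma,\qquad \tX\alpha=(\chi+2T')\alpha .
\end{equation}
For $Y=\tX Z$ it follows that
\begin{equation}\label{Omega}
\p_jY=\Omega\p_jZ,\qquad\tX\nu=\vartheta\nu,\qquad \Omega=\chi+\vartheta,
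\end{equation}
with a unique skew matrix $\vartheta$. Since $\beta=DJ/J-D\alpha/\alpha$, we have $\tX\beta=T'\beta+(d-1)D\chi-2T''$. So \eqref{D2} becomes
\begin{equation}\label{ceq}
2Dc+(d-1)D\chi=T'' .
\end{equation}

\emph{Step 2: a second linearization.} The difference $\delta_LX_L-X_L\delta_L$ is the Lie derivative along $\delta W-X_L\tau$. It commutes with $D$, so $D$ annihilates this vector field, which therefore vanishes. As $\delta_LT=0$, it follows that $\delta_L$ commutes with $\tX$.

Put $y=\tX w-\Omega w$. Applying $\delta_L$ to the first equation in \eqref{conf} and using \eqref{Omega}, we get
\[
(\p_jy+(\p_j\Omega)w)\cdot\p_kZ+(\p_ky+(\p_k\Omega)w)\cdot\p_jZ=2(\delta_L\chi)\gamma_{jk}.
\]
If $y$ has order at least zero, the symmetric product of $\kappa$ with the tangential part of its principal symbol is therefore a multiple of $\gamma$. Evaluating on a real vector orthogonal to $\kappa$ shows that the multiple is zero. Thus
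\begin{equation}\label{normal}
\text{if $y$ has order at least zero, its principal symbol is normal to the surface.}
\end{equation}

Next apply $\tX$ to \eqref{weq}. The principal symbol of $\tX\mathsf K$ is $(\vartheta-\chi)\mathsf k$, and $\tX q=Pq+(Q-T)Dq$. Modulo terms of order at most zero, we obtain
\begin{equation}\label{yeq}
Dy-Sy\equiv(c-2\chi-T')\mathsf Kq+\mathsf K(Q-T)Dq+\Xi w,
\end{equation}
where
\[
\Xi=\tX S-T'S-[\Omega,S]-D\Omega .
\]
Applying $\tX$ to $\p_jv=S\p_jZ$, and using $\tX v=DY+T'v$, gives $\Xi\p_jZ=0$.

The first term on the right of \eqref{yeq} has order $1$, and the other two have order at most $\frac12$. Since $\mathsf k$ is not normal, \eqref{normal} gives
\begin{equation}\label{cval}
c=2\chi+T' .
\end{equation}
Now $y$ has order at most zero. Its symbol of order zero is $b_{-1}\mathsf k-\Xi\nu/\alpha$, where $b_{-1}$ is the term of degree $-1$ of $Q$. By \eqref{normal}, the tangential part of $\Xi\nu$ is parallel to $\kappa^\sharp$ for every $\kappa$, so it vanishes. Hence $\Xi$ is a multiple of $\nu\otimes\nu$. The skew part of $\Xi$ is $-D\vartheta$. Together with \eqref{ceq} and \eqref{cval}, this yields
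\begin{equation}\label{DOm}
D\vartheta=0,\qquad (d+3)D\chi=-T'' .
\end{equation}

\emph{Step 3: the matrix $\Omega$ is constant.} By \eqref{DOm}, $D\Omega$ is independent of $x$. So $D\delta_L\Omega=0$, and hence $\delta_L\Omega=0$. Applying $\tX$ to \eqref{euler} gives
\begin{equation}\label{YY}
D^2Y=\Omega D^2Z-T''v .
\end{equation}
Differentiate with respect to $x^j$ and use \eqref{Omega}:
\begin{equation}\label{compat}
(D^2\chi)\p_jZ+(2D\chi+T'')\p_jv=(\p_j\Omega)D^2Z .
\end{equation}
After $\delta_L$ is applied, the only term of order two is $(2D\chi+T'')\p_jDw$. So $2D\chi+T''=0$, and \eqref{DOm} gives $T''=D\chi=0$.

Now \eqref{compat} says that $(\p_j\Omega)\nu=0$. Thus $\p_j\chi=0$ and $(\p_j\vartheta)\nu=0$. The tensor $((\p_j\vartheta)\p_kZ)\cdot\p_lZ$ is symmetric in $j,k$ by \eqref{Omega}, and it is skew in $k,l$, so it vanishes. Hence $\Omega$ is constant. By \eqref{Omega} and \eqref{YY}, $Y_0=Y-\Omega Z$ satisfies $\nabla Y_0=0$ and $D^2Y_0=0$.
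\end{proof}

\section{Treatment of plane waves}\label{plane}

Now let $d=1$, and write $\p=\p_x$. There are no null cones, and we use instead that symbols are polynomial. On $\xi>0$ we have $G=-i\p$. The map $\delta$ takes values in the span $M_0$, over local fields, of the elements $\p^jq$ and $\p^j\theta$ with $j\ge0$. These have orders $j$ and $j+\frac12$, so a nonzero element of $M_0$ has order at least zero.

Tensors are now densities of some weight. In particular $\theta$ has weight $1$, $a$ has weight $-1$, and $\lambda^2=a\xi$. For scalars put
\[
\cL_\pm f=D(a^{-1}Df)\mp i\p f .
\]
Then $\cL_+q=0$, whereas $\cL_-$ raises the order of each nonzero element of $M_0$ by exactly one.

We use the complex notation
\[
z=x+i(\eta+\tfrac12gt^2),\quad E=\p z,\quad F=D\bz,\quad A=DF=-ia\bar E,
\]
\[
f_z=\p f/E,\quad f_\bz=\p f/\bar E,\quad \ell=F_\bz=D\bar E/\bar E,\quad\rho=2F_z/A .
\]
For scalars, $D(f_\bz)=(Df)_\bz-\ell f_\bz$.

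The complex velocity $F$ is the boundary value of a holomorphic function. Its variation at a fixed point is $(\p q-iGq)/E$, whose symbol vanishes for $\xi>0$. Therefore
\begin{equation}\label{dF}
\delta F=i\theta F_z,\qquad\delta\bar F=2\p q/\bar E-i\theta\bar F_\bz .
\end{equation}
Let $\delta_z=\delta+L_{-i\theta/E}$ be the linearization at fixed $z$, and put $\sigma=\delta_z\bz=-2i\theta/E$. Then $\delta_zz=\delta_zF=0$. The commutator $[\delta_z,D]$ is a Lie derivative, and evaluating it on $\bz$ identifies it:
\begin{equation}\label{rules}
[\delta_z,D]=L_{-D\sigma/\bar E},\qquad \delta_zA=-\ell D\sigma,\qquad \rho Dq=-a\rho\theta=\ell\sigma .
\end{equation}

Say that a local field $f$ has order $k$ if $\delta f$ has order $k$ with a nowhere vanishing principal symbol. Such a field cannot vanish on an open set. By \eqref{dF}, $\bar F$ has order $1$, the fields $E$, $\bar E$, $\bar A$ have order $\frac32$, and $\bar\ell$, $\bar\rho$ have order $2$. On fields of order at least $2$, the operators $D$ and $\p$ raise the order by $\frac12$ and $1$. It follows that the two expressions
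\begin{equation}\label{nonzero}
\Theta=\rho_\bz-\frac{2\ell D\rho}{A}+\frac{2\rho\ell^2}{A}+\rho D\Bigl(\frac\ell A\Bigr),\qquad
\Theta'=D\bigl(A^{-1}D^2(\rho/\bar E)\bigr)
\end{equation}
are nonzero on a dense set, because their conjugates have orders $3$ and $\frac72$.

\subsection{Transported quantities}

\begin{lemma}\label{chiral}
If a scalar local field $c$ satisfies $\cL_-c=0$, then $D(Dc/A)=0$.
\end{lemma}

\begin{proof}
Put $\omega=Dc/A$ and $\mu=D\omega$. The equation $\cL_-c=0$ says that $c_\bz=\mu+\omega\ell$. Compatibility with $Dc=\omega A$ gives
\begin{equation}\label{c1}
A\omega_\bz=D\mu+2\ell\mu .
\end{equation}
Put $r=\delta_zc-\mu\sigma$. By \eqref{rules}, applying $\delta_z$ to $Dc=\omega A$ and to $\p c=D(\bar E\omega)$ gives
\[
A\delta_z\omega=Dr+\sigma D\mu,\qquad \p r=D\bigl(\bar E\delta_z\omega-\sigma\p\omega\bigr).
\]
With \eqref{c1}, the first of these becomes
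\begin{equation}\label{c2}
\delta_z\omega=\sigma\omega_\bz+(Dr-2\ell\mu\sigma)/A ,
\end{equation}
and the second becomes $\cL_-r=-2D(c_1\theta)$, where $c_1=\rho\mu$. On the other hand, \eqref{lin} gives
\[
\cL_-(c_1q)=(\cL_-c_1)q-2D(c_1\theta).
\]
So $\cL_-(r-c_1q)$ has order at most zero. Since $r-c_1q\in M_0$, it must vanish. Thus
\begin{equation}\label{c3}
\delta_zc=\mu\sigma+c_1q,\qquad\cL_-c_1=0 .
\end{equation}

This result applies to $c_1$ as well. Put $\omega_1=Dc_1/A$ and $\mu_1=D\omega_1=(c_1)_\bz-\omega_1\ell$. Then the coefficient of $\sigma$ in $\delta_zc_1$ is $\mu_1$. We now compute this coefficient from $c_1=\rho\mu$. By \eqref{c2}, \eqref{c3} and \eqref{rules},
\[
\delta_z\omega=\omega_1q+\sigma(\omega_\bz-\ell\mu/A),\qquad
\delta_z\mu=D\delta_z\omega-\omega_\bz D\sigma,\qquad\delta_z\rho=\rho\ell D\sigma/A .
\]
The terms in $D\sigma$ cancel in $\delta_z(\rho\mu)$, leaving
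\[
\delta_zc_1=\rho\mu_1q+\sigma\bigl(\ell\omega_1+\rho D(\omega_\bz-\ell\mu/A)\bigr).
\]
Comparison gives
\[
(\rho\mu)_\bz-2\ell D(\rho\mu)/A=\rho D(\omega_\bz-\ell\mu/A).
\]
Substitute $D(\omega_\bz)=\mu_\bz-\ell\omega_\bz$ and \eqref{c1}. All derivatives of $\mu$ cancel, and what remains is $\mu\Theta=0$. Hence $\mu=0$.
\end{proof}

\begin{lemma}\label{frozen}
Let $f$ be a local field with $Df=0$. If $f$ is a density of nonzero weight, then $f=0$. If $f$ is a scalar, then $f$ is constant.
\end{lemma}

\begin{proof}
The second statement is the first applied to $\p f$. For the first, suppose that $f\ne0$ on an open set. Taking a local root, we may assume that $f$ has weight one. Applying $\delta_z$ to $Df=0$ gives $D\delta_zf=\p(fD\sigma/\bar E)$.

Let $\equiv$ denote equality modulo $DM_0$. By \eqref{rules},
\[
fD\sigma/\bar E\equiv f\ell\sigma/\bar E=(f\rho/\bar E)Dq\equiv-cq,\qquad c=D(f\rho/\bar E).
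\]
Since $\p$ commutes with $D$, it follows that $\p(cq)\equiv0$. Using $\p q=iD\theta$ and $\theta=-a^{-1}Dq$, we also find $\p(cq)\equiv-i(\cL_-c)q$. Nonzero elements of $DM_0$ have order at least $\frac12$, so $\cL_-c=0$. Lemma~\ref{chiral} now gives $f\Theta'=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key} for $d=1$]
Parts (iii) and (iv) hold by assumption. Parts (i) and (ii) follow from Lemma~\ref{frozen}, applied to the coefficients of the monomials $\lambda^2b^2$ and $p$.
\end{proof}

The two lemmas also solve two linear equations in local fields:
\begin{align}
\cL_+c=0\quad&\Longrightarrow\quad c=\omega Dz+c_0,\label{sol1}\\
D^2y=ia\p y\quad&\Longrightarrow\quad y=y_0+y_1t+y_2z,\label{sol2}
\end{align}
with constant coefficients. For \eqref{sol1}, apply Lemma~\ref{chiral} to $\bar c$, and then apply Lemma~\ref{frozen} to $\omega=Dc/D^2z$ and to $c-\omega Dz$. For \eqref{sol2}, note that $\cL_+Dy=0$, and use \eqref{sol1} and Lemma~\ref{frozen}.

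\subsection{Solution of the determining system}

\begin{proof}[Proof of Proposition~\ref{point} for $d=1$]
Since $P$ and $Q$ are differential operators of order at most zero, $X_Lq=cq+TDq$ exactly. Equations \eqref{D1}, \eqref{D2} and the terms of degree zero in \eqref{E2} become
\begin{equation}\label{plansys}
X_La=2aDT+TDa,\qquad2Dc=D^2T+ia\p T,\qquad\cL_+c=0 .
\end{equation}
By \eqref{sol1}, $Dc=\omega D^2z=ia\omega E$ with $\omega$ constant. As $T$ is real, the real and imaginary parts of the second equation give
\[
T=2\Re(\omega z)+T_0+T_1t
\]
with constant $T_0$ and $T_1$.

Put $Y=X_Lz$. Applying $X_L$ to $D^2z=iaE$ gives
\[
(D^2-ia\p)Y=iE(2aDT+TDa).
\]
The potential in the falling frame, $\tilde\psi=\psi+gt\eta+\frac16g^2t^3$, satisfies $\p\tilde\psi=\Re(FE)$ and $D\tilde\psi=\frac12|F|^2$. Direct differentiation gives
\begin{align*}
(D^2-ia\p)\tilde\psi&=-ia\bar E\bar F,\\
(D^2-ia\p)(TDz)&=iE(2aDT+TDa)-2ia\bar\omega\bar E\bar F .
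\end{align*}
Therefore, by \eqref{sol2},
\begin{equation}\label{Yform}
Y=TDz-2\bar\omega\tilde\psi+y_0+y_1t+y_2z .
\end{equation}

It remains to show that $\omega=0$. We compute in two ways the coefficient of $q$ in $X_L\theta$, with respect to the basis $\p^jq$, $\p^j\theta$ of $M_0$.

First, $\theta=-a^{-1}Dq$ and $X_Lq=cq+TDq$. So this coefficient is $-a^{-1}Dc=-i\omega E$.

Second, $X_L\theta=\delta X^\eta+\p(W\theta)$, and $X^\eta=\Im(Y\bar E)$. By \eqref{dF}, the only factor in \eqref{Yform} whose linearization contains an undifferentiated $q$ is $\tilde\psi$. So the coefficient is $2\Im(\omega E)$.

The equality $-i\omega E=2\Im(\omega E)$ forces $\omega=0$. Now \eqref{Yform} is the required formula, with $\Omega$ equal to multiplication by $y_2$.
\end{proof}

\section{Summary and concluding remarks}\label{summary}

Theorems~\ref{thmsym} and~\ref{thmcons} give all quasi-local symmetries and conservation laws of periodic gravity water waves. The method has five steps.

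\begin{enumerate}
\item Pass from a conserved integral to its multipliers, and from these to a symmetry.
\item Linearize the symmetry equation and take symbols. Nested nonlocal operators then enter only through the singularities of the symbols.
\item Bound the order of the linearized symmetry. For $d\ge2$ use the motion of the complex null cones. For $d=1$ use that the symbols are polynomial.
\item Linearize the remaining equations again, to show that the symmetry acts as a point transformation.
\item Impose periodicity and the condition at the bottom.
\end{enumerate}

As a consequence, no quasi-local master symmetry or recursion operator can generate a hierarchy for \eqref{ww}. Also, no higher-order energy can be made into a new exact integral by adding finitely many quasi-local corrections.

Benjamin and Olver \cite{BO} found the point symmetries of water waves and the associated conservation laws. Olver \cite{O} proved that their list of local conservation laws is complete for plane waves without surface tension. His densities are functions of finitely many derivatives of the elevation and the potential, and so do not contain nested nonlocal operators. Further nonlocal conservation laws have been suggested in \cite{OC,GOT}, and Neveu \cite{N} found nonlocal quantities that are conserved to low order in the amplitude. Theorem~\ref{thmcons} shows that, for periodic waves, no new exact integral lies in the class of Definition~\ref{field}. The constants of motion in \cite{DDLZ} are residues of special analytic solutions and are not defined on open sets of smooth states.

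The known evidence against integrability of plane deep-water waves comes from five-wave resonances in the expansion about rest \cite{DLZ,CW}, in line with the theory of Zakharov and Schulman \cite{ZS}. The present argument uses no such expansion. It therefore applies at finite amplitude and finite depth, to densities that depend on time or are singular at rest, and to symmetries that are not Hamiltonian.

The idea of linearizing a symmetry and expanding in symbols comes from the theory of formal symmetries \cite{MSS}. A perturbative version for equations of Benjamin--Ono type is due to Mikhailov and Novikov \cite{MN}, and the term ``quasi-local'' is taken from \cite{MY}. Complex characteristic covectors also play a part in Shevyakov's classification of the local conservation laws of the Euler equations \cite{S}.

Three cases are not covered here: waves with surface tension, densities with unrestricted antiderivatives when $d=1$, and first integrals that cannot be written in finitely many of the operations of Definition~\ref{field}.

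\end{document}
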